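\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\inj}{\operatorname{inj}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bGa}{\boldsymbol\Gamma}

\begin{document}
\title[Almost Flat Manifolds without Curvature Bounds]{Almost Flat Manifolds and Local Structure of Collapse without Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^n$ be a complete Riemannian manifold of conjugate radius at least $1$. Assume that the unit ball of each tangent space has volume at most $V$ in the metric pulled back by the exponential map. With no bound on any curvature, we show:
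\begin{enumerate}
\item if $\diam M\le\epsilon(n,V)$, then $M$ is homeomorphic to an infranilmanifold;
\item for $\rho\le\epsilon(n,V)$, the universal cover of each ball $B_\rho(p)$ has injectivity radius $\rho$ at a lift of $p$, and after passing to a cover of bounded degree the inclusion $B_\rho(p)\subset B_1(p)$ factors up to homotopy through a nilmanifold;
\item the injectivity radius of $M$ decays at most exponentially.
\end{enumerate}
The first two statements come from a pointwise theorem, which assumes only a lower bound on the conjugate radius of one point and a polynomial bound on the number of geodesic loops at that point.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $M^n$ is a complete connected Riemannian manifold without boundary. We write $B_r(p)$ for an open metric ball, and $\inj(p)$ and $\conj(p)$ for the injectivity and conjugate radii at $p$. For $r\le\conj(p)$ the map $\exp_p$ is a local diffeomorphism on $\tilde B_r=\{v\in T_pM:|v|<r\}$, and we give this ball the pullback metric. Its volume $\tilde v_p(r)$ is the \emph{pullback volume} at $p$. The \emph{loop counting function} is
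$$N_p(r)=\#\{v\in T_pM:\ |v|\le r,\ \exp_pv=p\}.$$
It counts the oriented geodesic loops at $p$ of length at most $r$, including the constant one. A \emph{nilmanifold} is the quotient of a simply connected nilpotent Lie group $L$ by a lattice. An \emph{infranilmanifold} is a closed manifold obtained by dividing a nilmanifold by a finite group of affine maps acting freely.

If $l(p)$ is the length of a shortest non-constant geodesic loop at $p$, Klingenberg's lemma gives
\begin{equation}\label{eq-kling}
\inj(p)=\min\{\conj(p),\tfrac12l(p)\}.
\end{equation}
So under a lower bound on the conjugate radius, collapse is caused by short loops. When $|\sec|\le1$, three classical theorems describe this collapse. A closed manifold of small diameter is an infranilmanifold (Gromov \cite{Gr}, Ruh \cite{Ruh}). Every point has a neighborhood of definite size with a non-collapsed normal cover and a nilpotent structure (Cheeger--Fukaya--Gromov \cite{CFG}). The injectivity radius decays at most exponentially (Cheeger--Gromov--Taylor \cite{CGT}).

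Xu \cite{Xu} showed that near a given point the injectivity radius can be controlled with no reference to curvature:
\begin{equation}\label{eq-xu}
\inj(q)\ge\min\{\inj(p),\conj(q)\}-d(p,q).
\end{equation}
This estimate gives nothing beyond distance $\inj(p)$, so it does not describe the collapsed part of $M$. Here we prove curvature-free forms of the three theorems above. The first is the almost flat theorem.

\begin{theorem}\label{thm-flat}
There are constants $\epsilon(n,V)>0$ and $C(n)$ with the following property. If $M^n$ is closed and, for some $p\in M$,
$$\conj(M)\ge1,\qquad \tilde v_p(1)\le V,\qquad \diam M\le\epsilon(n,V),$$
then $M$ is homeomorphic to an infranilmanifold. Moreover, a cover of $M$ of degree at most $C(n)$ is homeomorphic to a nilmanifold.
\end{theorem}

The bound $\sec\le1$ gives $\conj(M)\ge\pi$, and $\Ric\ge-(n-1)$ then bounds $\tilde v_p(1)$. Hence Theorem \ref{thm-flat} contains the topological conclusion of Gromov's theorem. Its hypotheses can be met on every infranilmanifold, they imply no curvature bound, and neither of the first two can be omitted (Section \ref{sec-ex}).

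Theorem \ref{thm-flat} is a consequence of our main result, which involves only the geodesics issuing from a single point.

\begin{theorem}\label{thm-local}
For each $n$ and $d>0$ there are $\epsilon=\epsilon(n,d)>0$ and $C=C(n,d)$ with the following property. Suppose that $p\in M^n$, that $0<\rho\le\epsilon R$, and that
\begin{equation}\label{eq-hyp}
\conj(p)>R,\qquad N_p(R)\le (R/\rho)^d\,N_p(\rho).
\end{equation}
Put $U=B_\rho(p)$.
\begin{enumerate}[(1)]
\item Every non-constant geodesic loop at $p$ of length less than $2\rho$ has infinite order in $\pi_1(U,p)$. The exponential map of the universal cover of $U$ at a lift of $p$ embeds the open ball of radius $\rho$.
\item There are a connected cover $U'\to U$ of degree at most $C$ and a nilmanifold $Z$ of dimension at most $n$ such that $U'\to U\subset B_R(p)$ is homotopic to a composition $U'\to Z\to B_R(p)$.
\item If $\diam M<\rho$, then $M$ is homeomorphic to an infranilmanifold, and $U'$ is homeomorphic to a nilmanifold.
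\end{enumerate}
\end{theorem}

By (2), the map $\pi_j(U)\to\pi_j(B_R(p))$ is zero for all $j\ge2$. For $j=1$ its image has a nilpotent subgroup of index at most $C$ and step at most $n$. With the help of \eqref{eq-xu}, a bound on the pullback volume yields \eqref{eq-hyp} at all small scales.

\begin{corollary}\label{cor-local}
If $\conj\ge1$ on $B_1(p)$ and $\tilde v_p(1)\le V$, then the conclusions of Theorem \ref{thm-local} hold for every $\rho\le\epsilon(n,V)$, with $R=\frac14$ and $C=C(n)$.
\end{corollary}

\begin{remark}
The curvature hypothesis of the almost flat theorem has been weakened several times. Dai--Wei--Ye \cite{DWY} assume a two-sided Ricci bound and a lower bound on the conjugate radius. Petersen--Wei--Ye \cite{PWY} assume a bound on a weak harmonic norm, which follows from lower bounds on the Ricci curvature and the conjugate radius. Kapovitch \cite{Ka} combines an upper sectional bound with a lower Bakry--\'Emery Ricci bound. Huang--Kong--Rong--Xu \cite{HKRX} use a lower Ricci bound and a Reifenberg condition on local covers. Each of these results controls either curvature or the regularity of the metric on a local cover. Theorem \ref{thm-local} controls neither.

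Without curvature, Breuillard--Green--Tao \cite[Section 11]{BGT} proved a Margulis lemma for discrete groups acting on spaces with a packing bound. It gives virtual nilpotency of the group generated by short loops. It does not show that those loops are essential, and it does not address higher homotopy groups. These are the points settled by (1) and (2). Finally, a closed manifold without conjugate points whose fundamental group has polynomial growth is flat, by Lebedeva \cite{Le} and Burago--Ivanov \cite{BI}. Part (3) is a counterpart of that theorem at a finite scale, where nilmanifolds do occur.
\end{remark}

\begin{remark}\label{rem-limits}
The almost flat theorems quoted above give a diffeomorphism. We obtain only a homeomorphism, and we do not know whether an exotic infranilmanifold can satisfy the hypotheses of Theorem \ref{thm-flat}. For $n>4$, Davis' appendix to \cite{FKS} shows that some finite cover of $M$ is then diffeomorphic to a nilmanifold. The constants in Theorem \ref{thm-local} come from a compactness argument and are not effective.
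\end{remark}

The same hypotheses extend \eqref{eq-xu} to arbitrary distances. Here we follow the counting argument of \cite{CGT}, with Croke's inequality in place of curvature comparison.

\begin{theorem}\label{thm-decay}
Suppose that $\conj(M)\ge1$ and $\tilde v_x(1)\le V$ for all $x\in M$. There are $c,C>0$, depending only on $n$ and $V$, such that for all $p,q\in M$,
$$\inj(q)\ge c\,\min\{\inj(p),1\}^n\,e^{-C\,d(p,q)}.$$
\end{theorem}

We outline the proof of Theorem \ref{thm-local}. The loops at $p$ form a pseudo-group $G$ acting freely on $\tilde B_R$. In general $G$ need not embed in any group, and this is a main difficulty in the almost flat theorem (see \cite[Remark 2.6]{Ka}). By \eqref{eq-hyp} there is a scale $r$ with $\rho\ll r\ll R$ at which the loops form an approximate group. The local form of the theorem of Breuillard--Green--Tao finds a large nilprogression in it. We complete this progression to a lattice in a nilpotent Lie group. The lattice may have too large a rank, but the missing relations are central, and the free action on $\tilde B_R$ shows that imposing them creates no torsion. We get a lattice $\Gamma\subset L$ which agrees with $G$, up to bounded index, on the loops much shorter than $r$. This proves (1). Balls about the origins of $L$ and $T_pM$ are contractible, so maps between the two quotients can be built cell by cell, with errors of size $O(r)\ll R$. This proves (2), and (3) follows from topological rigidity.

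The passage from nilprogressions to lattices is in the spirit of \cite[Appendix C]{BGT}, Tessera--Tointon \cite{TT} and Zamora \cite{Za}. We prove directly the version we need.

Section \ref{sec-prelim} contains the facts about the pseudo-group and the statement taken from \cite{BGT}. In Section \ref{sec-model} we construct the lattice and prove all the results above. Examples are given in Section \ref{sec-ex}.

\section{Preliminaries on Geodesic Loops and Pullback Volume}\label{sec-prelim}
Fix $p$ and $R\le\conj(p)$, and write $\exp=\exp_p$. By the Gauss lemma, $v\mapsto|v|$ is $1$-Lipschitz for the pullback metric. Hence a path starting at $\exp v$ and of length less than $R-|v|$ has a unique lift to $\tilde B_R$ starting at $v$. Put
$$G=\{g\in\tilde B_R:\exp g=p\},\qquad G(r)=\{g\in G:|g|\le r\}.$$
For $r<R$ the set $G(r)$ is finite and has $N_p(r)$ elements. The zero vector, as an element of $G$, is denoted by $1$.

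For $g\in G$ and $|g|+|v|<R$, let $gv$ be the endpoint of the lift from $g$ of the path $t\mapsto\exp(tv)$, $0\le t\le1$. Taking $v\in G$ defines a partial product on $G$. Let $g^{-1}\in G$ be the initial vector of the loop $g$ traversed backwards, so $|g^{-1}|=|g|$. This is the pseudo-group of \cite{Gr,BK,CGT}. Its basic properties use no curvature.

\begin{lemma}\label{lem-pseudo}$ $
\begin{enumerate}[(1)]
\item The map $v\mapsto gv$ is a local isometry, $\exp(gv)=\exp v$, and $\big||gv|-|g|\big|\le|v|$.
\item If $|g|+|h|+|v|<R$, then $g(hv)=(gh)v$. If $2|g|<R$, then $gg^{-1}=g^{-1}g=1$.
\item If $|v|,|w|<R/3$ and $\exp v=\exp w$, then $w=gv$ for a unique $g$, and $|g|\le|v|+|w|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $v\mapsto gv$ is a continuous lift of $\exp$, and $g$ is joined to $gv$ by a path of length $|v|$. This gives (1). The maps $v\mapsto g(hv)$ and $v\mapsto(gh)v$ are lifts of $\exp$ on a ball which agree at the origin, so they are equal. The lift from $g$ of the reversed loop runs back along the ray to the origin, so $gg^{-1}=1$. In (3), $g$ must be the endpoint of the lift from $w$ of $t\mapsto\exp((1-t)v)$, and this endpoint has the required properties.
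\end{proof}

In particular $G(R/10)$, with the products whose values stay in it, is a cancellative local group in the sense of \cite{BGT}. The next lemma is a form of the torsion-freeness used in \cite{CGT}.

\begin{lemma}\label{lem-torsion}
Let $s=R/(10n+10)$. Then $G(s)$ contains no non-trivial subgroup.
\end{lemma}
\begin{proof}
Otherwise it contains a subgroup $H$ of prime order $q$. Let $E$ be the join of $n+2$ copies of $H$. It is an $n$-connected free $H$-complex of dimension $n+1$. We construct an equivariant map $E\to T_pM$ sending the $j$-skeleton into $\{|v|\le(j+1)s\}$. Send the vertices equivariantly to $H$. Given the map on the $(j-1)$-skeleton, choose one $j$-simplex in each orbit, extend over it inside the convex set $\{|v|\le js\}$, and translate by $H$.

The image lies in $Y=\bigcup_{h\in H}h\tilde B_{(n+3)s}$, an $n$-manifold on which $H$ acts freely by Lemma \ref{lem-pseudo}. So the classifying map $E/H\to BH$ factors up to homotopy through $Y/H$. It is injective on $H^{n+1}(BH;\mathbb F_q)\ne0$, because $E$ is $n$-connected. But $H^{n+1}(Y/H;\mathbb F_q)=0$, a contradiction.
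\end{proof}

\begin{lemma}\label{lem-volume}
Suppose that $\conj\ge1$ on $B_1(p)$, and let $0<t\le\frac18$. There is $c_n>0$ such that the following hold.
\begin{enumerate}[(1)]
\item Geodesics of length less than $\frac12$ issuing from $v\in T_pM$, $|v|\le\frac18$, are the unique minimizers between their endpoints.
\item $\tilde v_p(t)\ge c_nt^n$.
\item $N_p(\frac14)\le \tilde v_p(1)\,c_n^{-1}(t/2)^{-n}\,N_p(t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pullback metric and the Euclidean metric on $T_pM$ both have the form $dr^2+h_r$. Interpolate between them to get a complete metric of this form which equals the pullback metric on $\tilde B_{3/4}$. The origin has infinite injectivity radius in it. If $|v|\le\frac18$, then $\conj(v)\ge\frac58$, so \eqref{eq-xu} gives $\inj(v)\ge\frac12$. This proves (1).

It follows that every geodesic starting in $\tilde B_t$ reaches the boundary and minimizes until it does. For such domains Croke's isoperimetric inequality \cite[Theorem 11]{Cr} gives $\tilde v_p'(t)^n\ge c(n)\,\tilde v_p(t)^{n-1}$. Integrating proves (2).

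For (3), choose a maximal subset $\{g_a\}$ of $G(\frac14)$ with $|g_a^{-1}g_b|>t$ for $a\ne b$. The sets $g_aG(t)$ cover $G(\frac14)$. By Lemma \ref{lem-pseudo}, the sets $g_a\tilde B_{t/2}$ are disjoint isometric copies of $\tilde B_{t/2}$ in $\tilde B_1$. Now apply (2).
\end{proof}

We now state the result on approximate groups that we use. For elements $u_1,\dots,u_k$ of a local group, let $P(u_1,\dots,u_k;\ell_1,\dots,\ell_k)$ be the set of values of the words in $u_1^{\pm1},\dots,u_k^{\pm1}$ which contain at most $\ell_b$ letters $u_b^{\pm1}$ for each $b$. All these words are required to be defined.

\begin{theorem}[{\cite[Theorem 2.10 and Definition 2.6]{BGT}}]\label{thm-bgt}
Let $A$ be a finite symmetric set containing $1$ in a cancellative local group, with $A^{200}$ well defined. Suppose that $A^2\subset XA$ for a symmetric set $X\subset A^3$ with $|X|\le K$, and that $A^4$ contains no non-trivial subgroup. Then there are $C=C(K)\ge1$, $k\le C$ and a progression $P(u_1,\dots,u_k;\ell_1,\dots,\ell_k)\subset A^4$ such that
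\begin{enumerate}[(i)]
\item for $b<c$ and all choices of signs,
$$[u_b^{\pm1},u_c^{\pm1}]\in P\Big(u_{c+1},\dots,u_k;\frac{C\ell_{c+1}}{\ell_b\ell_c},\dots,\frac{C\ell_k}{\ell_b\ell_c}\Big);$$
\item the products $u_1^{n_1}\cdots u_k^{n_k}$ with $|n_b|\le\ell_b/C$ are distinct;
\item $|A|\le C\prod_b(2\ell_b+1)$.
\end{enumerate}
\end{theorem}

In \cite{BGT} there is no assumption on subgroups, and the conclusion holds modulo a finite subgroup contained in $A^4$. Under our assumption that subgroup is trivial.

\section{Nilpotent Models of the Pseudo-group}\label{sec-model}
Fix $n$ and $d$, and consider any sequence $(M_i,p_i,\rho_i,R_i)$ satisfying \eqref{eq-hyp} with $\rho_i/R_i\to0$. We first choose a scale, then construct a lattice modelling the pseudo-group at that scale, and then prove the theorems. The index $i$ is usually omitted.

\begin{lemma}\label{lem-scale}
The metrics can be rescaled so that $\rho\to0$, $R\to\infty$ and, for each integer $t\ge0$ and all large $i$,
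\begin{equation}\label{eq-doubling}
N_p(5^t/2)\le5^{4dt}N_p(1/2).
\end{equation}
\end{lemma}
\begin{proof}
Let $J=\lfloor\log_5(R/\rho)\rfloor$ and $f(j)=\log_5N_p(5^j\rho)$. Then $f$ is non-decreasing and $f(J)-f(0)\le d(J+1)$. Put $j_1=\lceil J/3\rceil$, and let $j_0$ maximize $f(j)-4dj$ among the integers $j_1\le j\le J$. Comparing $j_0$ with $j_1$ gives $4(j_0-j_1)\le J+1$. So $j_0$ and $J-j_0$ both tend to infinity. Rescale so that $5^{j_0}\rho=\frac12$. Comparing $j_0$ with $j_0+t$ gives \eqref{eq-doubling}.
\end{proof}

We keep this normalization and fix a non-principal ultrafilter on the indices. Limits and the phrase \emph{almost all $i$} refer to it, and sequences which agree for almost all $i$ are identified. A sequence of numbers is \emph{bounded} if its limit is finite, and \emph{infinitesimal} if its limit is $0$. We often use the following principle. If every sequence $x_i\in E_i$ has some property for almost all $i$, then for almost all $i$ every element of $E_i$ has it. Indeed, otherwise one could choose a sequence of counterexamples.

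Since $R\to\infty$, Lemma \ref{lem-pseudo} shows that the sequences $g_i\in G_i$ of bounded length form a group $\bG$. By Lemma \ref{lem-torsion}, subgroups of $G_i$ whose elements have uniformly bounded length are trivial for almost all $i$.

We shall also use sequences $L=(L_i)$ of simply connected nilpotent Lie groups of a fixed dimension. Their Lie algebras will carry inner products for which the brackets are bounded. We say that such a sequence has \emph{bounded brackets}, and we put $\|x\|=|\log x|$. By the Baker--Campbell--Hausdorff formula, multiplication is a polynomial map of bounded degree with bounded coefficients, and
\begin{equation}\label{eq-bch}
|\log(xy)-\log x-\log y|\le C\|x\|\,\|y\|\qquad\text{for }\|x\|,\|y\|\le1 .
\end{equation}
So the bounded sequences in $L$ form a group. Taking limits of coordinates maps this group homomorphically onto a simply connected nilpotent Lie group $L_\infty$. The kernel consists of the infinitesimal sequences. For lattices $\Gamma_i\subset L_i$, we write $\bGa$ for the group of bounded sequences in $\Gamma_i$.

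\begin{proposition}\label{prop-model}
There are a sequence $L$ with bounded brackets, lattices $\Gamma\subset L$, and partially defined maps $\iota:\Gamma\to G$ with the following properties.
\begin{enumerate}[(1)]
\item $L=\Gamma\cdot\{\|x\|\le1\}$.
\item $\iota$ induces an injective homomorphism $\bGa\to\bG$.
\item For each $T$, the set $\{g\in\bG:|g|\le T\}$ meets only finitely many left cosets of $\iota(\bGa)$.
\item For each $T$ there is $T'$ such that $\gamma\in\bGa$ and $|\iota(\gamma)|\le T$ imply $\|\gamma\|\le T'$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. A progression with long sides.} Let $A=G(1)$. Choose a maximal set $X\subset A^2$ for which the sets $xG(\frac12)$ are disjoint. These sets lie in $G(\frac52)$, so $|X|\le5^{4d}$ by \eqref{eq-doubling}. By maximality $A^2\subset XA$. Thus Theorem \ref{thm-bgt} applies to $A$ and $X\cup X^{-1}$, with a constant $C$ independent of $i$.

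We may assume that the rank is constant and that each $\ell_b$ is bounded or tends to infinity. Discard the generators $u_b$ with $\ell_b$ bounded. They do not occur in the commutators in (i) of the remaining generators, since the allowed number of occurrences is less than $1$. So, after renumbering, we have $u_1,\dots,u_k$ with all $\ell_b\to\infty$ which satisfy (i) and (ii). They also satisfy (iii) with a larger constant.

By (ii) and (iii), the set
$$Q=\{u_1^{n_1}\cdots u_k^{n_k}:|n_b|\le\ell_b/C\}\subset G(4)$$
has $|Q|\ge c|A|$, with $c>0$ independent of $i$. By \eqref{eq-doubling}, a maximal disjoint family of translates $xQ$ with $x\in G(T)$ has bounded size. Hence
\begin{equation}\label{eq-cover}
G(T)\text{ is covered by a bounded number of left translates of }QQ^{-1}.
\end{equation}

Give the letter $u_b^{\pm1}$ the \emph{weight} $1/\ell_b$, and a word the sum of the weights of its letters. By (i), for $b<c$ there is a word $W_{bc}$ in the letters of index greater than $c$, of weight $O(1/\ell_b\ell_c)$, such that
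\begin{equation}\label{eq-rel}
u_bu_cu_b^{-1}=u_c\,W_{bc}(u).
\end{equation}

\emph{Step 2. Completion to a lattice.}
\begin{claim*}
For $j=k+1,k,\dots,1$ there is a sequence $L^j$ with bounded brackets, whose Lie algebra has an orthonormal basis $e_j,\dots,e_k$ with $[e_b,e_c]\in\operatorname{span}(e_{c+1},\dots,e_k)$ for $b<c$. With $a_b=\exp(e_b/\ell_b)$, it has the following properties.
\begin{enumerate}[(a)]
\item The products $a_j^{n_j}\cdots a_k^{n_k}$ form a lattice $\Gamma^j$, which is presented by the relations $a_ba_ca_b^{-1}=a_cW_{bc}(a)$, $j\le b<c\le k$.
\item The formula $\iota(a_j^{n_j}\cdots a_k^{n_k})=u_j^{n_j}\cdots u_k^{n_k}$ defines a homomorphism $\bGa^j\to\bG$.
\end{enumerate}
\end{claim*}

We first note two consequences of the Claim for a given $j$.

The change of coordinates from $(t_b)$ to $\log\big(\exp(t_je_j)\cdots\exp(t_ke_k)\big)$ is a triangular polynomial map with bounded coefficients, and so is its inverse. Therefore $a_j^{n_j}\cdots a_k^{n_k}$ is bounded, or infinitesimal, exactly when all $n_b/\ell_b$ are. Since $|u_b^m|\le4$ for $|m|\le\ell_b$, the formula in (b) makes sense on bounded elements. By (ii), there is a fixed $\delta>0$ such that
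\begin{equation}\label{eq-proper}
\iota\text{ is injective on }\{\gamma:\|\gamma\|\le\delta\}.
\end{equation}

Next, $\|a_b\|=1/\ell_b$. By \eqref{eq-bch}, a word in the $a_b$ of small weight $\tau$ has norm $O(\tau)$. A word of bounded weight splits into a bounded number of such words, so all its initial segments are bounded. Applying (b) one letter at a time, we see that $\iota$ sends it to the same word in the $u_b$. Conversely, every bounded element of $\Gamma^j$ is a word of bounded weight.

The Claim is trivial for $j=k+1$. Assume it for $j+1$. For $c>j$ set
$$\alpha(a_c)=a_cW_{jc}(a)\in\Gamma^{j+1}.$$
This is a word of weight $O(1/\ell_c)$, and $\iota(\alpha(a_c))=u_j\iota(a_c)u_j^{-1}$ by \eqref{eq-rel}. Each defining relator of $\Gamma^{j+1}$ has infinitesimal weight. Substituting $\alpha(a_c)$ for $a_c$ in it gives an infinitesimal element $y$ with $\iota(y)=u_j\,1\,u_j^{-1}=1$. By \eqref{eq-proper}, $y=1$. So $\alpha$ extends to an endomorphism of $\Gamma^{j+1}$. It is triangular and unipotent, hence an automorphism, and by Malcev's theorem it extends to $L^{j+1}$.

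By \eqref{eq-bch},
$$d\alpha(e_c)=\ell_c\log\big(a_cW_{jc}(a)\big)=e_c+O(1/\ell_j),$$
and the error lies in $\operatorname{span}(e_{c+1},\dots,e_k)$. Thus $D=\ell_j\log d\alpha$ is a bounded, strictly triangular derivation. Define $L^j=\mathbb R\ltimes L^{j+1}$ by adding a unit vector $e_j$ with $\operatorname{ad}e_j=D$. The brackets are bounded, and conjugation by $a_j$ is $\alpha$. So $\Gamma^j=\mathbb Z\ltimes_\alpha\Gamma^{j+1}$ satisfies (a).

For (b) it is enough to check that
\begin{equation}\label{eq-conj}
\iota(\alpha^m\gamma)=u_j^m\,\iota(\gamma)\,u_j^{-m}
\end{equation}
when $\gamma\in\Gamma^{j+1}$ and $m/\ell_j$ are bounded. For $m=1$ this holds on the generators, and therefore on words of bounded weight. Since $d\alpha^{m'}=\exp(m'D/\ell_j)$, the elements $\alpha^{m'}\gamma$ with $|m'|\le|m|$ lie in one bounded set. For almost all $i$ the case $m=1$ holds on that whole set, and \eqref{eq-conj} follows by induction on $|m|$. This proves the Claim.

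Write $L=L^1$ and $\Gamma=\Gamma^1$. Reducing the coordinates one after another, we can write every element of $L$ as $\gamma\exp(t_1e_1)\cdots\exp(t_ke_k)$ with $\gamma\in\Gamma$ and $0\le t_b<1/\ell_b$. This gives (1), and shows that $\bGa\to L_\infty$ is onto.

\emph{Step 3. Removing the kernel.} Let $\mathbf K$ be the kernel of $\iota:\bGa\to\bG$. By \eqref{eq-proper}, it maps injectively onto a discrete subgroup of $L_\infty$. This subgroup is normal, because $\bGa\to L_\infty$ is onto. As $L_\infty$ is connected, the subgroup is central. The center of $L_\infty$ is a vector group. So $\mathbf K$ is free abelian, with a finite basis $w_1,\dots,w_s$ such that the limits of the vectors $\log w_a$ are linearly independent.

The commutators $[w_a,a_b]$ are infinitesimal elements of $\mathbf K$, so they are trivial. Hence, for almost all $i$, the elements $w_a$ are central in $L_i$. Let $K_i\subset\Gamma_i$ be the group they generate, and put
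$$V_i=\exp\operatorname{span}(\log w_a),\qquad \Pi_i=\exp\Big\{\sum t_a\log w_a:0\le t_a<1\Big\}.$$
By the independence of the limits, the bounded sequences in $K_i$ are exactly the elements of $\mathbf K$.

We claim that $\Gamma_i\cap V_i=K_i$ for almost all $i$. The finite group $(\Gamma_i\cap V_i)/K_i$ is represented by the bounded set $\Gamma_i\cap\Pi_i$. The product of two representatives is a third one times a product of some of the $w_a$. So $\iota(\Gamma_i\cap\Pi_i)$ is a subgroup of $G_i$ whose elements have bounded length, and it is therefore trivial. Thus every sequence of representatives belongs to $\mathbf K$, which proves the claim.

It follows that $\bar\Gamma=\Gamma/K$ is a lattice in the simply connected nilpotent group $\bar L=L/V$. With the quotient inner product, $\bar L$ has bounded brackets and (1) still holds. A bounded element of $\bar\Gamma$ has a bounded lift $y\in L$. Since $V=K\Pi$, some element of $y\Pi^{-1}$ lies in $\Gamma$. So $\bGa\to\bar{\bGa}$ is onto, and its kernel is $\mathbf K$. We replace $(L,\Gamma)$ by $(\bar L,\bar\Gamma)$ and define $\iota$ using lifts of least norm. This gives (2).

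Finally, $QQ^{-1}$ lies in the image under $\iota$ of a fixed ball $\{\|\gamma\|\le T_0\}$. By \eqref{eq-cover}, the set $\{|g|\le T\}$ is covered by finitely many translates $x_a\,\iota\{\|\gamma\|\le T_0\}$. This gives (3). If such a translate meets $\iota(\bGa)$, then $x_a\in\iota(\bGa)$, and this gives (4).
\end{proof}

The proposition lets us construct maps into $M$, although $\iota$ is only partially defined. Let $\hat Y\to Y$ be a sequence of principal $\Gamma$-coverings, with equivariant continuous maps $\beta:\hat Y\to L$. Put $\hat Y(T)=\{y:\|\beta(y)\|\le T\}$. A \emph{development} of $Y$ is a sequence of continuous maps $F:\hat Y(2)\to T_pM$, with uniformly bounded images, such that
\begin{equation}\label{eq-dev}
F(\gamma y)=\iota(\gamma)F(y)
\end{equation}
whenever $y$ and $\gamma y$ lie in $\hat Y(2)$. Such elements $\gamma$ are bounded.

Every orbit meets $\hat Y(1)$, by Proposition \ref{prop-model}(1). So $\exp\circ F$ descends to a continuous map $Y\to M$, whose image lies in $B_R(p)$ for almost all $i$. Also, for each fixed $T$ and almost all $i$, formula \eqref{eq-dev} extends $F$ to a continuous map on $\hat Y(T)$ with bounded image. The extension is well defined because $\iota$ is multiplicative on bounded elements.

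\begin{lemma}\label{lem-extend}
Suppose that the spaces $Y$ are locally finite regular cell complexes of bounded dimension. Suppose also that, for a fixed $T$, every closed cell has a lift to $\hat Y(T)$. Then every development of a subcomplex of $Y$ extends to $Y$.
\end{lemma}
\begin{proof}
We proceed by skeleta. For each cell on which $F$ is not yet defined, choose a lift in $\hat Y(T)$. On the boundary of this lift, $F$ is already defined and takes values in a ball $\tilde B_{T'}$, with $T'$ independent of the cell and of $i$. Extend it over the lift inside this convex subset of $T_pM$. On the translates of the lift which meet $\hat Y(2)$, define $F$ by \eqref{eq-dev}. Only bounded elements of $\Gamma$ are involved, so the image remains bounded. The number of steps is bounded as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Suppose that (1) or (2) fails for $\epsilon=1/i$ and $C=i$, for every $i$. The counterexamples form a sequence as above. We show that (1) and (2) hold for almost all $i$, with covers of bounded degree, which is a contradiction.

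\emph{The covering.} The elements of infinitesimal length form a subgroup $\bG^0\subset\bG$. By Proposition \ref{prop-model}(3), $\bG^0\cap\iota(\bGa)$ has finite index $m$ in $\bG^0$. Let $c_1=1,c_2,\dots,c_m\in\bG^0$ represent its right cosets. For $g\in\bG^0$ and $1\le a\le m$, there are a unique index $a\cdot g$ and a unique $x(a,g)\in\bGa$ with
\begin{equation}\label{eq-schreier}
c_ag=\iota(x(a,g))\,c_{a\cdot g}.
\end{equation}
By Proposition \ref{prop-model}(4), $\|x(a,g)\|\le T_1$ for a fixed $T_1$. Uniqueness gives
$$a\cdot(gh)=(a\cdot g)\cdot h,\qquad x(a,gh)=x(a,g)\,x(a\cdot g,h).$$
For almost all $i$, equation \eqref{eq-schreier} therefore defines $a\cdot g$ and $x(a,g)$ for all $g\in G_i(\sqrt{\rho_i})$. The two identities hold whenever $g$, $h$ and $gh$ lie in this set. These elements thus act on the right on $\Omega=\Gamma\times\{1,\dots,m\}$ by
$$(\gamma,a)\cdot g=(\gamma\,x(a,g),\,a\cdot g).$$
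This action commutes with the left action of $\Gamma$.

Let $\hat U$ be the quotient of $\Omega\times\tilde B_\rho$ by the relation
$$(\xi,gv)\sim(\xi\cdot g,v)\qquad\text{for }v,gv\in\tilde B_\rho .$$
Here $|g|<2\rho$, and the relation is an equivalence relation by Lemma \ref{lem-pseudo} and the identities above. Each local section of $\exp:\tilde B_\rho\to U$ trivializes the map $\hat U\to U$, $[\xi,v]\mapsto\exp v$. So this map is a covering with fiber $\Omega$. The quotient $U'=\Gamma\backslash\hat U$ is an $m$-sheeted cover of $U$, and $\hat U\to U'$ is a principal $\Gamma$-covering.

\emph{Proof of (1).} Let $g\ne1$ and $|g|<2\rho$. The geodesic loop $g$ lies in $U$, and its midpoint is represented both by $\frac12g$ and by $\frac12g^{-1}$. Since $\frac12g=g(\frac12g^{-1})$, its monodromy in $\hat U$ is $\xi\mapsto\xi\cdot g$. Put $h=g^{m!}$. Then $h\ne1$ by Lemma \ref{lem-torsion}, and $h$ fixes the index $1$. By \eqref{eq-schreier}, $\iota(x(1,h))=h$, so $x(1,h)\ne1$. As $\Gamma$ is torsion-free, the monodromy has infinite order.

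In particular, no $g\ne1$ with $|g|<2\rho$ fixes $(1,1)\in\Omega$. So the lift $v\mapsto[(1,1),v]$ of $\exp|_{\tilde B_\rho}$ is injective. The lift to the universal cover of $U$ is then injective too.

\emph{Proof of (2).} Let $Z=\Gamma\backslash L$, and regard $L\to Z$ as a principal covering with $\beta=\mathrm{id}$. Triangulate $Z$ so finely that each simplex has a lift to $\{\|x\|\le2\}$. Lemma \ref{lem-extend}, applied to the empty subcomplex, gives a development $H$ of $Z$. Let $h:Z\to B_R(p)$ be the induced map.

Next we construct an equivariant map $\beta:\hat U\to L$. Let $E\subset\hat U$ be the open set of all points $[(1,a),v]$. It projects onto $U'$. If $y$ and $\gamma y$ both lie in $E$, then $\|\gamma\|\le T_1$. Triangulate $U'$ so finely that each closed simplex has a lift to $E$, and choose one such lift for each simplex. Send the chosen vertices to $1\in L$, and continue equivariantly by skeleta. The boundary of a chosen simplex consists of bounded translates of chosen simplices. So its image lies in a ball $\{\|x\|\le T\}$, with $T$ independent of the simplex and of $i$. This ball is convex in exponential coordinates, and we extend $\beta$ inside it. After $n$ steps we have an equivariant map $\beta$ which is bounded on $E$. Let $f:U'\to Z$ be the induced map.

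If $[(\gamma,a),v]\in\hat U(2)$, then $\gamma$ is bounded. We may therefore define
$$F_0[(\gamma,a),v]=\iota(\gamma)\,c_a\,v .$$
By \eqref{eq-schreier} this does not depend on the representative. It is a development of $U'$, and it induces the projection $U'\to U\subset M$. A second development is $F_1=H\circ\beta$, which induces $h\circ f$. Apply Lemma \ref{lem-extend} to $U'\times[0,1]$, with the product cells and with $F_0,F_1$ on its two ends. We obtain a homotopy in $B_R(p)$ between the projection and $h\circ f$. Finally, replace $U'$ by one of its components.

It remains to show that $\dim L\le n$. Suppose not, and fix a large $T$. Apply the Borsuk--Ulam theorem to $H$ on the sphere of radius $T$ in the Lie algebra. It gives $x\in L$ with $\|x\|=T$ and $H(x)=H(x^{-1})$. Write $x=\gamma y$ and $x^{-1}=\gamma'y'$, with $\gamma,\gamma'\in\Gamma$ and $\|y\|,\|y'\|\le1$. Then
$$\iota(\gamma'^{-1}\gamma)H(y)=H(y'),$$
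so $|\iota(\gamma'^{-1}\gamma)|\le|H(y)|+|H(y')|$, a bound independent of $T$. By Proposition \ref{prop-model}(4), the norm of $\gamma'^{-1}\gamma$ has a bound independent of $T$. The same is then true of $x^2=y'^{-1}\gamma'^{-1}\gamma y$. But $\|x^2\|=2T$, a contradiction. This establishes (1) and (2).

\emph{Proof of (3).} If $\diam M<\rho$, then $U=B_R(p)=M$. By (2), the covering $U'\to M$ factors up to homotopy through the aspherical space $Z$. A covering is injective on $\pi_1$ and bijective on the higher homotopy groups. Hence $M$ is aspherical, and $\pi_1(U')$ embeds in the nilpotent group $\pi_1(Z)$.

A closed aspherical manifold with virtually nilpotent fundamental group is homeomorphic to an infranilmanifold, and to a nilmanifold if the group is nilpotent. For $n\ne3,4$ this is the theorem of Farrell--Hsiang \cite{FH}. For $n=4$ it follows from Freedman--Quinn \cite[Section 11.5]{FQ}, and for $n=3$ from geometrization \cite{MT}. We apply it to $M$ and to $U'$.
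\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-local} and Theorem \ref{thm-flat}]
By Lemma \ref{lem-volume}(3), if $\rho$ is small in terms of $n$ and $V$, then
$$N_p(\tfrac14)\le V c_n^{-1}(\rho/2)^{-n}N_p(\rho)\le(4\rho)^{-(n+1)}N_p(\rho).$$
This is \eqref{eq-hyp} with $R=\frac14$ and $d=n+1$, which proves the corollary. Theorem \ref{thm-flat} is the case $\rho>\diam M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-decay}]
Put $s=1/(10n+10)$. We first compare the loop counts at two points $x,y$ with $d(x,y)\le s/2$. Choose $v\in T_xM$ with $\exp_xv=y$ and $|v|\le s/2$. The loops at $y$ of length at most $s$ lift to geodesics from $v$. By Lemma \ref{lem-volume}(1), these have distinct endpoints. By Lemma \ref{lem-pseudo}(3), each endpoint has the form $gv$ with $|g|\le2s$. Hence, by Lemma \ref{lem-volume}(3),
$$N_y(s)\le N_x(2s)\le K N_x(s),\qquad K=Vc_n^{-1}(s/2)^{-n}.$$
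Iterating along a minimal geodesic gives
\begin{equation}\label{eq-chain}
N_q(s)\le K^{1+2d(p,q)/s}N_p(s).
\end{equation}

Let $t=\min\{\inj(p),s\}$. Every non-constant loop at $p$ has length at least $2t$. So the translates of $\tilde B_t$ by the elements of $G(s)$ are disjoint, and Lemma \ref{lem-volume}(2) gives $N_p(s)\le V/(c_nt^n)$.

If $q$ has a non-constant loop $g$ of length $l\le s$, then the powers $g^j$ with $0\le j\le s/l$ are distinct, by Lemma \ref{lem-torsion}. So $N_q(s)>s/l$. By \eqref{eq-kling}, in all cases $\inj(q)\ge s/(2N_q(s))$. Combining this with \eqref{eq-chain} and the bound on $N_p(s)$ proves the theorem.
\end{proof}

\section{Sharpness of the Hypotheses}\label{sec-ex}
We close with examples which show the scope of the results.

\begin{example}
Every infranilmanifold has metrics with $|\sec|\le1$ and arbitrarily small diameter (see \cite{Gr,FH}). They satisfy $\conj\ge\pi$ and $\tilde v_p(1)\le V(n)$. So Theorem \ref{thm-flat} characterizes the infranilmanifolds, up to homeomorphism, by a condition that does not mention curvature.
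\end{example}

\begin{example}
Gromov \cite{Gr} and Buser--Gromoll \cite{BG} constructed metrics on $S^3$ with $\sec\le1$ and diameter $D\to0$. Their conjugate radius is at least $\pi$. Hence the volume bound in Theorem \ref{thm-flat} and the counting bound in Theorem \ref{thm-local} cannot be dropped. Theorem \ref{thm-local}(3) shows that for all such metrics, and all choices of $p$,
$$\frac{\log N_p(1)}{\log(1/D)}\longrightarrow\infty .$$
The same holds for metrics with $\conj(p)>1$ and $D\to0$ on any closed manifold that is not homeomorphic to an infranilmanifold. Rescaled closed hyperbolic manifolds show that the polynomial bound in \eqref{eq-hyp} cannot be replaced by an exponential one.

The bound on the conjugate radius is needed too. On small round spheres, the integral of $|\det d\exp_p|$ over the unit ball of $T_pM$ is uniformly bounded.
\end{example}

\begin{example}
The hypotheses of Theorem \ref{thm-flat} bound the curvature on neither side. Let $n\ge2$, let $h_0$ be the flat metric on $\mathbb R^n/\epsilon\mathbb Z^n$, and let $\varphi\ne0$ be a smooth compactly supported function on $\mathbb R^n$. For fixed $\epsilon$ and $\Lambda$, consider
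$$h=\big(1+\Lambda\delta^2\varphi(x/\delta)\big)h_0 .$$
As $\delta\to0$, the metric $h$ converges to $h_0$ in $C^1$. Its curvature is $O(\Lambda)$ and is supported in a ball of radius $O(\delta)$. A geodesic of length $2$ spends time $O(\delta/\epsilon)$ in that ball, so its Jacobi fields are close to the flat ones. Hence $\conj\ge1$ for small $\delta$, and $\tilde v_p(1)$ is close to its Euclidean value. However, the scalar curvature takes values of order $\Lambda$ with both signs.
\end{example}

\begin{example}
Under the hypotheses of Corollary \ref{cor-local}, the local covers need not be close to Euclidean at any uniform scale. Let $\Sigma_\delta$ be a flat cone of angle $4\pi$, smoothed within distance $\delta$ of its vertex so that its curvature is non-positive. A ball of radius $r$ in $\Sigma_\delta$ has area at most $2\pi r^2$. So the product of $\Sigma_\delta$ with a circle of length $\delta$ has no conjugate points and satisfies $\tilde v_p(1)\le4\pi$. As $\delta\to0$ these manifolds collapse, while their universal covers converge to a space with a singular line.
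\end{example}

\begin{thebibliography}{99}
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.
\bibitem{BI} D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994), 259--269.
\bibitem{BG} P. Buser and D. Gromoll, \emph{On the almost negatively curved 3-sphere}, Lecture Notes in Math. 1339, Springer, 1988, 78--85.
\bibitem{BK} P. Buser and H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).
\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992), 327--372.
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.
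\bibitem{Cr} C. Croke, \emph{Some isoperimetric inequalities and eigenvalue estimates}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980), 419--435.
\bibitem{DWY} X. Dai, G. Wei and R. Ye, \emph{Smoothing Riemannian metrics with Ricci curvature bounds}, Manuscripta Math. 90 (1996), 49--61.
\bibitem{FH} F. T. Farrell and W. C. Hsiang, \emph{Topological characterization of flat and almost flat Riemannian manifolds $M^n$ $(n\ne3,4)$}, Amer. J. Math. 105 (1983), 641--672.
\bibitem{FKS} D. Fisher, B. Kalinin and R. Spatzier, \emph{Global rigidity of higher rank Anosov actions on tori and nilmanifolds}, with an appendix by J. F. Davis, J. Amer. Math. Soc. 26 (2013), 167--198.
\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
\bibitem{Gr} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978), 231--241.
\bibitem{HKRX} H. Huang, L. Kong, X. Rong and S. Xu, \emph{Collapsed manifolds with Ricci bounded covering geometry}, Trans. Amer. Math. Soc. 373 (2020), 8039--8057.
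\bibitem{Ka} V. Kapovitch, \emph{Mixed curvature almost flat manifolds}, Geom. Topol. 25 (2021); arXiv:1911.09212.
\bibitem{Le} N. Lebedeva, \emph{On spaces of polynomial growth with no conjugate points}, St. Petersburg Math. J. 16 (2005), 341--348.
\bibitem{MT} J. Morgan and G. Tian, \emph{The geometrization conjecture}, Clay Math. Monographs 5, Amer. Math. Soc., 2014.
\bibitem{PWY} P. Petersen, G. Wei and R. Ye, \emph{Controlled geometry via smoothing}, Comment. Math. Helv. 74 (1999), 345--363.
\bibitem{Ruh} E. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. 17 (1982), 1--14.
\bibitem{TT} R. Tessera and M. Tointon, \emph{Properness of nilprogressions and the persistence of polynomial growth of given degree}, Discrete Anal. (2018), Paper No. 17.
\bibitem{Xu} S. Xu, \emph{Local estimate on convexity radius and decay of injectivity radius in a Riemannian manifold}, Commun. Contemp. Math. 20 (2018).
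\bibitem{Za} S. Zamora, \emph{Limits of almost homogeneous spaces and their fundamental groups}, Groups Geom. Dyn. 18 (2024).
\end{thebibliography}

\end{document}
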